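# Dynamic scaling for the MBO scheme with random initial labels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the scaling limit of the MBO scheme started from a random assignment of two equally large classes in the plane. The labels are independent on the cells of a honeycomb. As the cells shrink, the iterates converge in law to a random flow of smooth curves, both for the heat kernel and on a random data cloud. The limit is the curve shortening flow of the conformal loop ensemble $\mathrm{CLE}_6$, and its law is invariant under parabolic dilations. It is also the long-time limit of mean curvature flow from the same labels, which proves the dynamic scaling hypothesis of coarsening theory for this flow. We deduce that the energy density is asymptotic to a constant times $t^{-1/2}$, and we obtain the exact distribution of enclosed areas. The main analytic step is a well-posedness theorem for curve shortening flow from fractal loops that touch themselves.

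**Keywords:** MBO scheme, clustering, mean curvature flow, coarsening, percolation.

**MSC2020:** 53E10, 60K35 (Primary); 60J67, 82C26, 65M12, 62H30 (Secondary).

## 1. Introduction

### 1.1. Motivation

Krämer and Laux [KL] analyze the volume-preserving MBO scheme for clustering through its continuum limit. They require the initial clusterings to converge to a partition of finite perimeter. This excludes a random assignment, one of the initializations they mention. Random labels converge weakly to a constant, and their energy diverges.

From such data the scheme coarsens: small domains vanish and the typical size grows. The central conjecture about this process is the *dynamic scaling hypothesis* [Mu, Br]. For motion by curvature, it predicts that the pattern at time $t$, shrunk by the factor $\sqrt t$, has a nontrivial limit law. Bounds on coarsening rates have been studied since the work of Kohn and Otto [KO]; see [MS] for the volume-preserving flow. Such bounds do not produce a limit law. To our knowledge, the hypothesis has not been proved for any curvature-driven evolution in dimension two or higher.

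We prove it for planar mean curvature flow from independent labels, identify the limit, and show that the MBO scheme converges to the same object.

### 1.2. The Scheme

Tile $\mathbb R^2$ by regular hexagons of side $\delta$ and give them independent fair labels $\pm1$. Call the resulting function $\sigma^0$. With the heat kernel $G_h(x)=(4\pi h)^{-1}e^{-|x|^2/4h}$, the scheme of Merriman, Bence and Osher [MBO] is
$$\sigma^{\ell+1}=\operatorname{sign}(G_h*\sigma^\ell).\tag{1}$$
We also consider a data cloud $X$, given by an independent Poisson process of intensity $N$, and the graph scheme with Gaussian weights
$$\sigma^{\ell+1}(x)=\operatorname{sign}\sum_{y\in X}G_h(x-y)\,\sigma^\ell(y).\tag{2}$$
Formula (2) uses only the labels of data points, but it defines a label at every $x\in\mathbb R^2$. In both schemes a tie keeps the old label.

Both schemes preserve volume. By symmetry and the ergodic theorem, each class has density $1/2$ at every step. Thus the threshold $0$ is the order statistic of [KL] for two classes of equal size.

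### 1.3. Controlling the Flow via Swept Area

The initial labels form a critical percolation configuration, so their interfaces converge to the loops of $\mathrm{CLE}_6$. These loops are not rectifiable, and they touch themselves at infinitely many points. Reconnecting the strands at a single touching point can change the evolution macroscopically. The flow therefore cannot be continuous as a function of the initial *set*. We show that it is continuous as a function of the initial *loop*. The proof has three steps.

1. The area swept out by a homotopy cannot increase when all its curves move by curvature. Uniformly close loops of bounded $p$-variation, with $p<2$, are joined by a homotopy of small area. This gives a unique limit.
2. The length at time $t$ is controlled by the lengths of inscribed polygons of mesh at most $\sqrt t$. This gives smoothness of the limit and the sharp energy bound.
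3. The scheme respects barriers whose error per step is exponentially small in $\delta^2/h$. It therefore retains the microscopic connections for a macroscopic time.

### 1.4. Context

Convergence of (1) for a fixed initial set is due to Evans [Ev] and Barles–Georgelin [BG]. See [LL] for graphs and [Kr] for the volume-preserving scheme on manifolds. Hairer, Lê and Rosati [HLR] treat the Allen–Cahn equation with rapidly mixing random data. Their interfaces emerge as the nodal set of a smooth Gaussian field, which has a length scale of its own.

The link between planar coarsening and percolation was found by physicists. Arenzon, Bray, Cugliandolo and Sicilia [ABCS] predicted the area distribution in Theorem 3 from a formula of Cardy and Ziff [CZ]. Barros, Krapivsky and Redner [BKR] predicted the probability in Corollary 1.

The closest analytic result is due to Lauer [La]. He showed that a Jordan curve of zero area becomes smooth instantly, by bounding its later length through coarse properties of the initial curve. His theorem does not cover self-touching loops.

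We borrow three devices. The first is the ramps of Altschuler and Grayson [AG], which Perelman [Pe] applied to families of curves. The second is Young's removal of partition points [Yo]. The third is the use of distance functions as barriers, from [ESS, Ev].

## 2. Main Results

### 2.1. Curve Shortening from Rough Loops

A *loop* is a continuous map $\gamma:\mathbb R/\mathbb Z\to\mathbb R^2$, up to reparametrization. Let $d(\gamma,\gamma')$ be the infimum of $\|\gamma-\gamma'\|_\infty$ over parametrizations, and set
$$V_p(\gamma)=\sup\sum_i|\gamma(u_{i+1})-\gamma(u_i)|^p,$$
where the supremum is over cyclic partitions. Let $D_0(\gamma)$ be the set of points about which $\gamma$ has nonzero winding number, and let $T(\gamma)=|D_0(\gamma)|/2\pi$.

For a flow $\gamma_t$ of Jordan curves we write $D_t(\gamma)$ for the enclosed domain. It is empty from the extinction time on.

**Theorem 1 (Well-posedness).** *Let $1<p<2$. Let $\alpha_k$ be smooth Jordan curves with $V_p(\alpha_k)\le M$ and $d(\alpha_k,\gamma)\to0$. Then $T(\alpha_k)\to T(\gamma)$. On compact subintervals of $(0,T(\gamma))$, the curve shortening flows of $\alpha_k$ converge smoothly to a flow $\gamma_t$ of smooth Jordan curves, which shrinks to a point at time $T(\gamma)$.*

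*This flow depends only on $\gamma$, and $D_t(\gamma)\to D_0(\gamma)$ in $L^1$ as $t\downarrow0$. If $\gamma'$ is another such limit, then*
$$\sup_{t\ge0}|D_t(\gamma)\,\triangle\, D_t(\gamma')|\le C_p\,M\,d(\gamma,\gamma')^{2-p}.\tag{3}$$

We call such limits $\gamma$ *admissible*.

### 2.2. Dynamic Scaling

Almost surely, the interfaces of $\sigma^0$ are disjoint simple closed polygons. Round their corners within distance $\delta/100$, by a fixed rule that scales with $\delta$, and let them move by curvature. Each cluster moves with its boundary and keeps its label. We denote this mean curvature flow by $\sigma_\delta(x,t)$. It has the law of $\sigma_1(x/\delta,t/\delta^2)$.

Let $\mathcal L$ be the full-plane $\mathrm{CLE}_6$, that is, the scaling limit of the interfaces. Evolve its loops by Theorem 1. Define $\sigma_*:\mathbb R^2\times(0,\infty)\to\{\pm1\}$ by changing the sign across each evolving loop, and choose the global sign by a fair coin. Part (a) below justifies this definition.

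Convergence in law will always mean convergence both in $L^1_{\rm loc}(\mathbb R^2\times(0,\infty))$ and of finite-dimensional distributions.

**Theorem 2 (Scaling limit).**

*(a) Almost surely all loops of $\mathcal L$ are admissible, and for $t>0$ their flows are disjoint and locally finite. The law of $\sigma_*$ is invariant under translations and rotations of the plane, and under $(x,t)\mapsto(\lambda x,\lambda^2t)$ for every $\lambda>0$.*

*(b) As $\lambda\to\infty$, the fields $\sigma_1(\lambda x,\lambda^2t)$ converge in law to $\sigma_*$.*

*(c) Let $\delta\to0$ and*
$$h\le 10^{-4}\,\delta^2/|\log\delta|.\tag{4}$$
*Then the iterates $\sigma^{\lfloor t/h\rfloor}(x)$ of (1) converge in law to $\sigma_*$.*

*(d) The same holds for the graph scheme (2) if, in addition, $N\delta^2h^2/|\log h|\to\infty$.*

### 2.3. Exact Laws

For the flow $\sigma_1$, let $E(t)$ be the expected interface length per unit area. Let $n(a,t)$ be the expected number, per unit area, of interfaces that enclose an area greater than $a$.

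**Theorem 3.** *There is $e_*\in(0,\infty)$ such that, for every $a\ge0$,*
$$\lim_{t\to\infty}\sqrt t\,E(t)=e_*,\qquad \lim_{t\to\infty}t\,n(at,t)=\frac1{4\sqrt3\,\pi\,(a+2\pi)}.$$
*Moreover, $\mathbb E[\sigma_1(0,t)\,\sigma_1(\sqrt t\,x,t)]\to F(|x|)$ as $t\to\infty$. The function $F$ vanishes at infinity and obeys Porod's law*
$$F(r)=1-\tfrac4\pi e_*r+o(r)\qquad(r\downarrow0).$$

On a bounded domain the threshold $0$ no longer preserves volume, and a class can vanish. This is the defect that the constraint in [KL] is designed to remove. We can compute how often it occurs.

**Corollary 1.** *Let $Q_\delta$ be rectangles that converge to the unit square and whose sides lie on symmetry axes of the honeycomb. Run (1) on $Q_\delta$ with the Neumann heat kernel, and assume (4). For every fixed $t>2/\pi$, the probability that only one class remains at time $t$ converges to*
$$\frac12+\frac{\sqrt3}{2\pi}\log\frac{27}{16}=0.644\ldots$$

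Our results do not cover unequal class sizes, more than two classes, or time steps $h\gtrsim\delta^2$. The energy asymptotics concern the flow; we do not prove convergence of the thresholding energies.

Section 3 proves Theorem 1, Section 4 proves Theorem 2, and Section 5 derives the exact laws.

## 3. The Inner Workings of the Rough Flow

By Gage–Hamilton [GH] and Grayson [G1], the curve shortening flow of a smooth Jordan curve $\alpha$ stays smooth and embedded. It loses area at rate $2\pi$ and shrinks to a round point at time $T(\alpha)$. Before that time it depends continuously on $\alpha$ in the smooth topology.

Disjoint curves stay disjoint. Comparison with shrinking circles therefore gives:
$$\text{if }\operatorname{dist}(x,\alpha)>\sqrt{2t},\text{ then the flow does not reach }x\text{ up to time }t.\tag{5}$$

We need three lemmas. The *area* of a homotopy $c:\mathbb R/\mathbb Z\times[0,1]\to\mathbb R^2$ is $\iint|c_u\wedge c_\theta|\,du\,d\theta$. Its intermediate curves need not be embedded or immersed. Let $\mathcal N_r(\gamma)$ be the maximal number of non-overlapping arcs of $\gamma$ of diameter at least $r$. Then $\mathcal N_r(\gamma)\le V_p(\gamma)r^{-p}$.

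**Lemma 1.** *If smooth Jordan curves $\alpha,\beta$ are joined by a smooth homotopy of area $A$, then $|D_t(\alpha)\triangle D_t(\beta)|\le A$ for all $t\ge0$.*

**Lemma 2.** *Let $1<p<2$. Smooth Jordan curves with $V_p(\alpha),V_p(\beta)\le M$ and $d(\alpha,\beta)<\rho$ are joined by a smooth homotopy of area at most $C_pM\rho^{2-p}$.*

**Lemma 3.** *The length $L(t)$ of the flow of a smooth Jordan curve $\alpha$ satisfies*
$$L(t)\le4\sum_{j\ge0}8^{-j}\,r_j\,\mathcal N_{r_j}(\alpha),\qquad r_j=2^{-j}\sqrt t/5.$$

*Proof of Theorem 1.*

*Step 1: Convergence in $L^1$.* Lemmas 1 and 2 give (3) for smooth Jordan curves. Hence $D_t(\alpha_k)$ is Cauchy in $L^1$, uniformly in $t\ge0$. The limit is continuous in $t$ and satisfies (3). Interlacing two approximating sequences shows that it depends only on $\gamma$. Here we may use the larger of two exponents, since $V_q\le V_p^{q/p}$ for $q>p$.

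Since $V_p(\gamma)\le M$, the trace of $\gamma$ is covered by at most $Mr^{-p}+1$ sets of diameter at most $r$. It therefore has zero area. Off the trace, winding numbers converge. So the limit at $t=0$ is $D_0(\gamma)$, and $T(\alpha_k)\to T(\gamma)$. From now on assume $T(\gamma)>0$.

*Step 2: Smooth compactness.* Fix $0<t_0<T(\gamma)/4$. By Lemma 3, the lengths at time $t_0$ are at most $CMt_0^{(1-p)/2}$. Set $Y=\int\kappa^2ds$. Since $L'=-Y$, there are times $t_k\in[t_0,2t_0]$ at which $Y$ is bounded independently of $k$. We have
$$Y'=-2\int\kappa_s^2+\int\kappa^4,\qquad \|\kappa\|_\infty^2\le \frac YL+2Y^{1/2}\|\kappa_s\|_2,\qquad \frac1L\le\frac Y{4\pi^2}.$$
Hence $Y'+\int\kappa_s^2\le2Y^3$. So $Y$ and $\iint\kappa_s^2$ are bounded on an interval of fixed length after $t_k$, and $\|\kappa\|_\infty$ is bounded at some time before $3t_0$.

The maximum principle for $\kappa$ and the standard derivative estimates now bound all derivatives of $\kappa$ on a slightly later interval of fixed length. Along a subsequence, the flows converge smoothly on an open interval $I\subset(t_0,4t_0)$ to a flow of immersed closed curves.

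*Step 3: The limit is embedded.* Suppose that at some time in $I$ the limit curve $c$, parametrized by arclength, has $c(u_1)=c(u_2)$ with $u_1\ne u_2$. As a limit of embedded curves it has no transversal crossings. The two strands are therefore graphs over a common tangent line, and they are ordered in a space-time neighborhood. By the strong maximum principle,
$$c(u_1+s)=c(u_2\pm s)\quad\text{for small }s.$$
Repeating the argument extends this identity for as long as the two parameters differ.

With the minus sign the parameters eventually meet, which contradicts local injectivity. With the plus sign $c$ covers a closed curve $m\ge2$ times, so its rotation index is divisible by $m$. This is impossible, because the index is $\pm1$.

*Step 4: Conclusion.* By Grayson's theorem the limit extends smoothly until it shrinks to a point. By continuous dependence, smooth convergence persists until then. The enclosed domains are the limits from Step 1, so they do not depend on the subsequence or on $t_0$. Let $t_0\downarrow0$. ∎

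### 3.1. Monotonicity of the Swept Area

*Proof of Lemma 1.* It suffices to treat $t<\min\{T(\alpha),T(\beta)\}$. After that time one domain is empty and the area of the other decreases.

For $\varepsilon>0$ lift the homotopy to
$$\tilde c(u,\theta)=(c(u,\theta),\varepsilon u)\in\mathbb R^2\times\mathbb R/\varepsilon\mathbb Z.$$
Each curve $\tilde c(\cdot,\theta)$ is a *ramp*, meaning that its tangent has positive third component. By [AG], the flow $\partial_t\tilde c=\partial_s^2\tilde c=:H$ of a ramp is smooth for all times. It depends smoothly on $\theta$.

Let $W$ be the part of $\partial_\theta\tilde c$ normal to the curve. Differentiating the flow in $\theta$ and taking normal parts gives
$$\nabla_t^\perp W=(\nabla_s^\perp)^2W+\langle H,W\rangle H.$$
For $\nu>0$, the function $w=(|W|^2+\nu^2)^{1/2}$ therefore satisfies $w_t\le w_{ss}+|H|^2w$. Since $\partial_t(ds)=-|H|^2ds$, we obtain
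$$\frac d{dt}\int w\,ds\le0.\tag{6}$$
Let $\nu\downarrow0$ and integrate in $\theta$. It follows that the area $A_\varepsilon(t)=\iint|W|\,ds\,d\theta$ of the lifted homotopy is nonincreasing.

Projection to the plane does not increase area. Let $\alpha_t^\varepsilon,\beta_t^\varepsilon$ be the projected end curves. The difference of their winding numbers about $x$ is the degree of the projected homotopy at $x$. By the area formula,
$$\int|\operatorname{wind}(\alpha_t^\varepsilon,x)-\operatorname{wind}(\beta_t^\varepsilon,x)|\,dx\le A_\varepsilon(t)\le A_\varepsilon(0).$$

As $\varepsilon\downarrow0$ we have $A_\varepsilon(0)\to A$. Viewed as periodic curves in $\mathbb R^3$, the two end ramps converge smoothly to the regular curves $\alpha$ and $\beta$, whose flows are smooth on $[0,t]$. Continuous dependence gives $\alpha_t^\varepsilon\to\alpha_t$ and $\beta_t^\varepsilon\to\beta_t$. Fatou's lemma finishes the proof. ∎

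### 3.2. Homotopies of Small Area

*Proof of Lemma 2.* Choose smooth regular parametrizations with $|\alpha-\beta|<\rho$. Inscribe polygons with common parameter values, so fine that the linear homotopies from the curves to the polygons have negligible area.

Suppose the polygons have $k\ge2$ vertices. For each polygon, the $p$-th powers of the side lengths sum to at most $M$. Hence there is a parameter value at which all four adjacent sides have length at most $(4M/k)^{1/p}$. Remove this vertex from both polygons. This sweeps out two triangles of total area at most $(4M/k)^{2/p}$.

Continue until $m=\lceil M\rho^{-p}\rceil$ vertices remain. Since $2/p>1$, the area swept out is at most
$$\sum_{k>m}(4M/k)^{2/p}\le C_pM^{2/p}m^{1-2/p}\le C_pM\rho^{2-p}.$$

Join the remaining polygons linearly. If $m=1$, this sweeps out no area. Otherwise $m\le2M\rho^{-p}$. By Hölder's inequality both polygons have length at most $M^{1/p}m^{1-1/p}$. They are $\rho$-close, so the area is at most $2M\rho^{2-p}$.

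The concatenated homotopy is Lipschitz. Smoothing it, with its ends kept fixed, changes its area arbitrarily little. ∎

### 3.3. The Length Estimate

*Proof of Lemma 3.* Set $L=0$ after extinction. We claim that for all $t\ge0$ and $r>0$,
$$L(t+16r^2)\le\max\{4r\mathcal N_r(\alpha),\ L(t)/8\}.\tag{7}$$

Cut $\alpha$ successively into arcs of diameter $r$ and one remainder. This gives an inscribed polygon $f_0$ with $|f_0-\alpha|\le r$ and length at most $P:=2r\mathcal N_r(\alpha)$. If $\mathcal N_r(\alpha)=0$, take $f_0$ constant.

Let $f$ solve $f_t=f_{ss}$ on the evolving curve, with initial value $f_0$. Then $q=f_s$ solves $q_t=q_{ss}+\kappa^2q$. As in (6), it follows that $\int|f_s|\,ds\le P$ at all times.

The difference $g$ between the position vector and $f$ also solves $g_t=g_{ss}$. Therefore
$$|g|\le r,\qquad \frac d{dt}\int|g|^2ds\le-2\int|g_s|^2ds.$$
Suppose $L(t+16r^2)>2P$. On $[t,t+16r^2]$ we then have $\int|g_s|\,ds\ge L-P\ge L/2$, and so $\int|g_s|^2ds\ge L/4$. Integrating in time gives $r^2L(t)\ge8r^2L(t+16r^2)$. This proves (7).

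Let $t_j=64r_j^2/3$. Then $t_0\le t$ and $t_j=t_{j+1}+16r_j^2$. By (7), $L(t_j)\le4r_j\mathcal N_{r_j}(\alpha)+L(t_{j+1})/8$. Iterate, using $8^{-j}L(0)\to0$. ∎

## 4. Convergence to the Self-Similar Flow

Let $\mathcal L_\delta$ be the set of interfaces of $\sigma^0$. We use four known facts about critical site percolation on the triangular lattice.

- **(P1)** As $\delta\to0$, $\mathcal L_\delta$ converges in law to $\mathcal L$, in the Hausdorff metric on sets of loops induced by $d$, with the plane compactified to a sphere. The law of $\mathcal L$ is invariant under translations, rotations and dilations [Sm, CN]. We discard constant loops.
- **(P2)** Let $K(z,r)$ be the maximal number of non-overlapping interface arcs crossing $B_{2r}(z)\setminus B_r(z)$. Then $\mathbb EK(z,r)^2\le C$. There is $\omega\in(0,\frac12)$ such that, for $r\ge\delta$, a loop of diameter at least $R$ meets $B_r(z)$ with probability at most $C(r/R)^{2\omega}$. These are the standard consequences of the Russo–Seymour–Welsh and van den Berg–Kesten inequalities; see [AB].
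- **(P3)** For fixed $\varepsilon>0$ and $\delta\le r\le1$, two different loops of diameter at least $\varepsilon$ meet $B_r(z)$ with probability at most $C_\varepsilon r^{9/8}$. This holds because the alternating four-arm exponent is $5/4$ [SW].
- **(P4)** Almost surely, the number of loops of $\mathcal L$ that wind around $0$, and have distance between $r$ and $1$ from it, is asymptotic to $|\log r|/(2\sqrt3\,\pi)$ as $r\downarrow0$. Indeed, by [SSW] the logarithmic conformal radii of the nested loops form a random walk with mean step $-2\sqrt3\,\pi$, and Koebe's theorem compares conformal radius with distance.

To each $\gamma\in\mathcal L_\delta$ we attach three smooth curves. Let $\gamma^\circ$ be its rounded version. Let $\gamma^-$ and $\gamma^+$ be the inner and outer parallel polygons at distance $\delta/4$, rounded in the same way.

All these curves are mutually disjoint. The curves $\gamma^\pm$ have distance at least $\delta/5$ from every interface. Each version is within distance $\delta$ of $\gamma$ in the metric $d$, and corresponding arcs have comparable diameters. Upper bounds on $\mathcal N_r$ and $V_p$ therefore carry over from $\gamma$ to its versions, with changed constants.

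Let $\mathcal C$ be a cluster with outer boundary $\gamma$ and inner boundaries $\gamma_i$. Its *core* at time $t$ is
$$U_t(\mathcal C)=D_t(\gamma^-)\setminus\bigcup_i\overline{D_t(\gamma_i^+)}.$$
Call a loop *$R$-relevant* if it meets $\overline B_R$ and has diameter at least $1/R$.

Theorem 2 rests on two propositions.

**Proposition 1.** *Every sequence $\delta\to0$ has a subsequence along which the configurations can be coupled with $\mathcal L$ so that the following holds almost surely.*

*(i) Each $\gamma\in\mathcal L$ is the limit of loops $\gamma_\delta\in\mathcal L_\delta$ with bounded $V_p$, where $p=2-\omega/2$.*

*(ii) For each $R$, only finitely many $\gamma\in\mathcal L$ are $R$-relevant. For small $\delta$, their approximations $\gamma_\delta$ include all $R$-relevant loops of $\mathcal L_\delta$.*

*(iii) Different loops of $\mathcal L$ intersect in a set of zero length.*

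**Proposition 2.** *Assume the hypotheses of Theorem 2(c) or (d), and fix $R$. With probability tending to one, $\sigma^\ell$ equals the label of $\mathcal C$ on $U_{\ell h}(\mathcal C)$, for every cluster $\mathcal C$ meeting $B_R$ and every $\ell\le R^2/h$.*

*Proof of Theorem 2.* We work in the coupling of Proposition 1.

*Step 1: The limit.* The loops are admissible by (i), since their approximations can be replaced by $\gamma_\delta^\circ$. Small loops vanish early, and (5) passes to the limit. So (ii) gives local finiteness.

For two loops $\gamma\ne\gamma'$, the domains $D_t$ are either nested for all $t$ or disjoint for all $t$, because this is true of the approximations. Suppose their boundaries touch at a positive time. By the strong maximum principle they then coincide. The domains are thus nested and have the same area, so $D_0(\gamma)=D_0(\gamma')$ up to a null set.

These two nonempty open sets then have the same closure. The boundary of that closure has positive length and lies in both traces, contradicting (iii). Hence the flows are disjoint.

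By uniqueness in Theorem 1, the flow commutes with Euclidean motions and parabolic dilations. Together with (P1) this proves (a).

*Step 2: The flow.* Let $\Gamma\subset\mathbb R^2\times(0,\infty)$ be the union of the limiting interfaces and their extinction points. It is relatively closed, and its time slices have zero area. By stationarity, a fixed point almost surely avoids $\Gamma$. The global sign of the labels is a fair coin independent of $\mathcal L_\delta$. We may thus arrange that $\sigma_\delta(0,1)=\sigma_*(0,1)$ whenever the former is defined.

Let $\mathcal K$ be a compact subset of the complement of $\Gamma$ that contains $(0,1)$. Choose $R$ with $\mathcal K\subset B_{R/2}\times(R^{-2},R^2/32)$. For small $\delta$ there are three kinds of loops in $\mathcal L_\delta$.

- If the diameter is below $1/R$, all three versions vanish before time $R^{-2}$.
- If the loop misses $\overline B_R$, then by (5) all of $\mathcal K$ lies on one and the same side of its three evolving versions.
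- Otherwise the loop is one of finitely many $\gamma_\delta$. By Theorem 1, the flows of all three versions converge to the flow of $\gamma$. Near a positive extinction time they are confined to a small disc about the extinction point.

Consequently, two points of $\mathcal K$ are separated by the same number of interfaces in $\sigma_\delta$ as in $\sigma_*$. So $\sigma_\delta=\sigma_*$ on $\mathcal K$ for small $\delta$. Since $\mathcal K$ and the original sequence were arbitrary, (b) follows.

*Step 3: The schemes.* The same three cases show that no point of $\mathcal K$ lies in the closed region between the flows of $\gamma^-$ and $\gamma^+$, for any $\gamma\in\mathcal L_\delta$. Each $(x,t)\in\mathcal K$ therefore lies in the core of the evolving cluster that contains it. By (5), this cluster initially meets $B_R$.

By Proposition 2, with probability tending to one, $\sigma^\ell(x)=\sigma_*(x,\ell h)$ whenever $(x,\ell h)\in\mathcal K$. This proves (c) and (d). ∎

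### 4.1. Regularity of the Interfaces

Let $o(\gamma)$ be the center of the bounding box of $\gamma$. For a translation-invariant function $f\ge0$ on loops, let $\langle f\rangle_\delta$ be the mean, per unit area, of $\sum f(\gamma)$ when each $\gamma\in\mathcal L_\delta$ is placed at $o(\gamma)$. Define $\langle f\rangle_*$ in the same way for $\mathcal L$.

**Lemma 4.** *For all $r,R,S>0$,*
$$\big\langle\mathcal N_r\mathbf 1_{\operatorname{diam}\ge R}\big\rangle_\delta\le Cr^{-2}(r/R)^\omega,\qquad\Big\|\sum_{\gamma\subset B_S}\mathcal N_r(\gamma)\Big\|_{L^2(\mathbb P)}\le CS^2r^{-2}.$$

*Proof.* An arc of diameter at least $r$ crosses $B_{r/4}(z)\setminus B_{r/8}(z)$ for every $z$ within distance $r/8$ of its starting point. Hence
$$\mathcal N_r(\gamma)\le Cr^{-2}\int K_\gamma(z,r/8)\,dz,$$
where $K_\gamma$ counts crossings by $\gamma$ alone. The second bound follows from (P2) and Minkowski's inequality; its left side vanishes if $r>2S$.

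By periodicity, the first quantity is at most $Cr^{-2}$ times the average over $z$ of $\mathbb E[K(z,r/8)\mathbf 1_{A_z}]$. Here $A_z$ is the event that a loop of diameter at least $R$ meets $B_r(z)$.

For $r\ge\delta$, use (P2) and the Cauchy–Schwarz inequality. For $r<\delta$, the variable $K(z,r/8)$ is bounded, and it vanishes unless $z$ is within distance $r$ of an edge of the honeycomb. The average is then at most $C(r/\delta)(\delta/R)^\omega\le C(r/R)^\omega$. ∎

*Proof of Proposition 1.* Sorting increments by size gives
$$V_p(\gamma)\le\sum_{j\in\mathbb Z}2^{(1-j)p}\,\mathcal N_{2^{-j}}(\gamma).$$
Since $p>2-\omega$, Lemma 4 bounds the expected sum of $V_p$ over the loops in $B_S$ of diameter at least $1/R$, uniformly in $\delta$. By (P2), all $R$-relevant loops lie in $B_S$ with probability close to one when $S$ is large. So the sum $Y_\delta(R)$ of $V_p$ over all $R$-relevant loops is tight.

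Let $Z_\delta(R,j)$ count the dyadic squares of side $2^{-j}$ in $B_R$ that are within distance $2^{-j}$ of two different $R$-relevant loops. By (P3), $\mathbb EZ_\delta(R,j)\le C_R2^{7j/8}$ for small $\delta$.

By (P1) and Skorokhod's theorem, we can couple along a subsequence so that $\mathcal L_\delta$ and all $Y_\delta(R)$, $Z_\delta(R,j)$ with $R,j\in\mathbb N$ converge almost surely. The $R$-relevant loops then have bounded number, diameter and $V_p$. This gives (i) and the finiteness in (ii).

By the Borel–Cantelli lemma, $\lim_\delta Z_\delta(R,j)=o(2^j)$ as $j\to\infty$. Hence, if two different discrete loops converge along a subsequence to nonconstant loops, the limits meet in a set of zero length. This proves (iii). It also shows that two different discrete loops cannot approach the same loop of $\mathcal L$. Hausdorff convergence now gives the rest of (ii). ∎

### 4.2. Barriers for the Scheme

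Let $\Phi$ be the standard normal distribution function.

**Lemma 5.** *Let $U_t$ be a bounded open set whose boundary consists of finitely many disjoint smooth closed curves moving by curvature. Each curve is removed at its extinction time. Set $\rho(x,t)=\operatorname{dist}(x,U_t)$. If $\eta\ge\sqrt{8h}$, then*
$$G_h*\mathbf 1_{\{\rho(\cdot,t)<\eta\}}\ \ge\ \Phi\Big(\frac{\eta-\rho(\cdot,t+h)}{\sqrt{2h}}\Big)-e^{-\eta^2/16h}.$$
*The same holds on a flat torus.*

*Proof.* Fix $\eta'<\eta$ and $\varepsilon>0$. For $0<\tau\le h$ set
$$u(\cdot,\tau)=G_\tau*\mathbf 1_{\{\rho(\cdot,t)<\eta\}},\qquad m(x,\tau)=\Phi\Big(\frac{\eta'-\rho(x,t+\tau)}{\sqrt{2\tau}}\Big)-u(x,\tau)-\varepsilon\tau.$$
It suffices to show $m\le e^{-\eta^2/16h}$.

By (5), $\rho(\cdot,t_2)\ge\rho(\cdot,t_1)-\sqrt{2(t_2-t_1)}$ for $t_1<t_2$. This has three consequences.

- We have $\limsup_{\tau\downarrow0}\sup_xm\le0$.
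- At extinction times, $m$ can only jump downward.
- If $\rho(x,t+\tau)=0$, then $B_{\eta/2}(x)\subset\{\rho(\cdot,t)<\eta\}$. So $u\ge1-e^{-\eta^2/16h}$ there, and the claim holds at such points.

Suppose the claim fails. Take the first interval between extinction times in which it fails, and maximize $m$ over this interval up to a time of failure. The maximum is attained at a point $(x_0,\tau_0)$ with $\lambda_0:=\rho(x_0,t+\tau_0)>0$, and $\tau_0$ is not the left endpoint.

Write $x_0=y+\lambda_0e$, where $y$ is a nearest boundary point and $e$ is a unit normal at $y$. Let $c(s,\tau)$ describe the boundary curve, moving in the normal direction, with $s$ arclength at time $\tau_0$ and $c(0,\tau_0)=y$. Consider
$$\Psi(s,\lambda,\tau)=\Phi\Big(\frac{\eta'-\lambda}{\sqrt{2\tau}}\Big)-u\big(c(s,\tau)+\lambda e,\tau\big)-\varepsilon\tau.$$
Since $\rho(c+\lambda e,t+\tau)\le\lambda$, the function $\Psi$ has a local maximum over $\tau\le\tau_0$ at $(0,\lambda_0,\tau_0)$.

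The first term of $\Psi$ solves the heat equation in $(\lambda,\tau)$. At the maximum, $c_\tau=c_{ss}$ and the vectors $c_s,e$ are orthonormal. Hence
$$0\le(\partial_\tau-\partial_s^2-\partial_\lambda^2)\Psi=-(u_\tau-\Delta u)-\varepsilon=-\varepsilon,$$
a contradiction. ∎

*Proof of Proposition 2.* By symmetry it suffices to treat the label $+1$. Let $U_t$ be the union of the cores of the clusters with this label that meet $B_R$. Set
$$\zeta=\frac{\delta h}{10R^2},\qquad O_\ell=\Big\{\operatorname{dist}(\cdot,U_{\ell h})<\frac\delta5-\ell\zeta\Big\},\qquad f_\ell=2\cdot\mathbf 1_{O_\ell}-1.$$
For $\ell\le R^2/h$ the radii in this definition are at least $\delta/10$. By (4),
$$e^{-\delta^2/1600h}\le\delta^3e^{-\delta^2/3200h}\le C\delta^2\sqrt h.$$
For small $\delta$, Lemma 5 therefore gives
$$G_h*f_\ell\ \ge\ 2\Phi\big(\zeta/\sqrt{2h}\big)-1-C\delta^2\sqrt h\ \ge\ \mu:=c_R\,\delta\sqrt h\qquad\text{on }O_{\ell+1}.\tag{8}$$
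Initially $\sigma^0\ge f_0$. For the scheme (1), inequality (8) gives $\sigma^\ell\ge f_\ell$ by induction, which is the claim.

For the scheme (2), the same induction works provided that
$$\Sigma_\ell(x)=\frac1N\sum_{y\in X}G_h(x-y)f_\ell(y)$$
is positive on $O_{\ell+1}$. Condition on the labels, so that the $f_\ell$ are deterministic. By (P2) and (5), we may assume that all $O_\ell$ lie in a fixed ball $B_S$, at the cost of an arbitrarily small probability.

We have $\mathbb E\Sigma_\ell=G_h*f_\ell$ and $\|G_h\|_2^2,\|G_h\|_\infty\le1/h$. Bernstein's inequality for Poisson sums gives
$$\mathbb P\big(|\Sigma_\ell(x)-G_h*f_\ell(x)|>\mu/2\big)\le2e^{-cNh\mu^2}=2e^{-c_R'N\delta^2h^2}.$$
Take a union bound over all $\ell$ and over a grid of mesh $h^3$ in $B_S$. There are $O(h^{-7})$ terms, so the total probability tends to zero.

Finally, $|\nabla G_h(z)|\le Ch^{-3/2}e^{-|z|^2}$. Hence all $\Sigma_\ell$ and their means are Lipschitz on $B_S$, with a common constant that is $O(h^{-3/2})$ in probability. The error between grid points is $O(h^{3/2})=o(\mu)$. By (8), $\Sigma_\ell>0$ on $O_{\ell+1}$ for all $\ell$, with probability tending to one. ∎

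## 5. Exact Laws of the Coarsening Process

### 5.1. Energy, Areas and Correlations

*Proof of Theorem 3.*

*Step 1: Convergence of densities.* Let $f(\gamma)$ be either the length of the flow of $\gamma$ at time $1$, or the indicator of $|D_0(\gamma)|>a+2\pi$. For discrete loops we use the version $\gamma^\circ$. With $\delta=t^{-1/2}$, scaling and periodicity show that $\langle f\rangle_\delta$ equals $\sqrt t\,E(t)$ in the first case and $t\,n(at,t)$ in the second.

In the first case $f$ is bounded by Lemma 3. In the second, $f\le\mathcal N_1$. Lemma 4 gives in both cases
$$\langle f\mathbf 1_{\operatorname{diam}\ge R}\rangle_\delta\le CR^{-\omega},\qquad\Big\|\sum_{\gamma\subset B_S}f(\gamma)\Big\|_{L^2(\mathbb P)}\le CS^2.\tag{9}$$
Loops of diameter below $1$ do not contribute. By Proposition 1, Theorem 1 and Fatou's lemma, the first bound also holds for $\mathcal L$.

Scale invariance then shows that
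$$\langle\mathbf 1_{|D_0|>b}\rangle_*=c_*/b\qquad(b>0)\tag{10}$$
for some finite $c_*$. In particular, almost surely no loop has area exactly $a+2\pi$.

In the coupling of Proposition 1, we therefore have $f(\gamma_\delta)\to f(\gamma)$ in both cases. For the length, the case $T(\gamma)=1$ is covered because length decreases along the flow and tends to zero at extinction.

Weight the loops by a continuous, compactly supported probability density in $o(\gamma)$ and by a continuous cutoff in the diameter. The second bound in (9) gives convergence of the expected sums. The first removes the cutoff. Hence $\langle f\rangle_\delta\to\langle f\rangle_*<\infty$. For the length, this limit defines $e_*$.

*Step 2: The constant $c_*$.* By stationarity and (10), the expected number of loops that wind around $0$ and have area in $[b_1,b_2]$ is
$$\int_{b_1}^{b_2}b\cdot\frac{c_*}{b^2}\,db=c_*\log\frac{b_2}{b_1}.$$
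For these loops consider the pairs $\big(\log\operatorname{dist}(0,\gamma),\ \frac12\log|D_0(\gamma)|\big)$. They form a point process whose law is invariant under diagonal translations. Its two coordinate projections therefore have the same intensity.

The second projection has intensity $2c_*$. By (P4) and the ergodic theorem, the first has intensity $1/(2\sqrt3\,\pi)$. So $c_*=1/(4\sqrt3\,\pi)$. This proves the formula for $n$. It also shows that interfaces are present at time $1$, so $e_*>0$.

*Step 3: Correlations.* Theorem 2 gives convergence to $F(|x|)=\mathbb E[\sigma_*(0,1)\sigma_*(x,1)]$.

By (5), $\sigma_\delta(x,1)$ is determined by the initial label at $x$ and the loops that meet $B_2(x)$. By (P2), these loops lie in $B_{r/3}(x)$ except with probability $Cr^{-2\omega}$. Independence and symmetry give $|F(r)|\le Cr^{-2\omega}$.

Let $Q$ be the unit square. Then
$$\frac{1-F(r)}r=\mathbb E\int_Q\frac{|\sigma_*(x+re_1,1)-\sigma_*(x,1)|}r\,dx.$$
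As $r\downarrow0$, the integral converges almost surely to $|\partial_1\sigma_*(\cdot,1)|(Q)$. It is dominated by the total variation on a larger square, which is integrable. The jumps have size $2$, and by rotation invariance the first component of the normal has mean absolute value $2/\pi$. The limit is thus $4e_*/\pi$. ∎

### 5.2. Loss of a Class on the Square

*Proof of Corollary 1.* Even reflection extends the labels to a honeycomb labeling of a flat torus of area $4|Q_\delta|$. It turns the Neumann scheme into (1). By the torus case of Lemma 5, the induction based on (8) applies to the cores of both labels.

If all interfaces on the torus are contractible, all their versions vanish by time $2|Q_\delta|/\pi$. One core is then the whole torus, so only one class remains. A noncontractible embedded curve, on the other hand, flows smoothly forever [G2]. If one is present, the cores of both labels stay nonempty and both classes survive.

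A noncontractible interface exists exactly when an interface in $Q_\delta$ joins two opposite sides. An interface joins the left and right sides exactly when the label $+1$ crosses horizontally but not vertically.

The horizontal crossing probability tends to $1/2$ [Sm]. The probability of crossing in both directions converges to the value given by Watts' formula, proved in [Du]. For the square this value is $\frac14+\frac{\sqrt3}{4\pi}\log\frac{27}{16}$ [Ma]. Horizontal and vertical interfaces exclude each other. So both classes survive with limiting probability
$$2\Big(\frac12-\frac14-\frac{\sqrt3}{4\pi}\log\frac{27}{16}\Big)=\frac12-\frac{\sqrt3}{2\pi}\log\frac{27}{16}.\qquad∎$$

## References

[AB] M. Aizenman, A. Burchard. Hölder regularity and dimension bounds for random curves. *Duke Math. J.* 99 (1999).

[ABCS] J. J. Arenzon, A. J. Bray, L. F. Cugliandolo, A. Sicilia. Exact results for curvature-driven coarsening in two dimensions. *Phys. Rev. Lett.* 98 (2007).

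[AG] S. J. Altschuler, M. A. Grayson. Shortening space curves and flow through singularities. *J. Differential Geom.* 35 (1992).

[BG] G. Barles, C. Georgelin. A simple proof of convergence for an approximation scheme for computing motions by mean curvature. *SIAM J. Numer. Anal.* 32 (1995).

[BKR] K. Barros, P. L. Krapivsky, S. Redner. Freezing into stripe states in two-dimensional ferromagnets and crossing probabilities in critical percolation. *Phys. Rev. E* 80 (2009).

[Br] A. J. Bray. Theory of phase-ordering kinetics. *Adv. Phys.* 43 (1994).

[CN] F. Camia, C. M. Newman. Two-dimensional critical percolation: the full scaling limit. *Comm. Math. Phys.* 268 (2006).

[CZ] J. Cardy, R. M. Ziff. Exact results for the universal area distribution of clusters in percolation, Ising, and Potts models. *J. Stat. Phys.* 110 (2003).

[Du] J. Dubédat. Excursion decompositions for SLE and Watts' crossing formula. *Probab. Theory Related Fields* 134 (2006).

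[ESS] L. C. Evans, H. M. Soner, P. E. Souganidis. Phase transitions and generalized motion by mean curvature. *Comm. Pure Appl. Math.* 45 (1992).

[Ev] L. C. Evans. Convergence of an algorithm for mean curvature motion. *Indiana Univ. Math. J.* 42 (1993).

[GH] M. Gage, R. S. Hamilton. The heat equation shrinking convex plane curves. *J. Differential Geom.* 23 (1986).

[G1] M. A. Grayson. The heat equation shrinks embedded plane curves to round points. *J. Differential Geom.* 26 (1987).

[G2] M. A. Grayson. Shortening embedded curves. *Ann. of Math.* 129 (1989).

[HLR] M. Hairer, K. Lê, T. Rosati. The Allen–Cahn equation with generic initial datum. *Probab. Theory Related Fields* 186 (2023).

[KL] F. Krämer, T. Laux. An efficient volume-preserving MBO scheme for data clustering and classification. arXiv:2412.17694.

[KO] R. V. Kohn, F. Otto. Upper bounds on coarsening rates. *Comm. Math. Phys.* 229 (2002).

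[Kr] F. Krämer. Weighted, multiphase, volume-preserving mean curvature flow as limit of the MBO scheme on manifolds. arXiv:2508.09064.

[La] J. Lauer. A new length estimate for curve shortening flow and low regularity initial data. *Geom. Funct. Anal.* 23 (2013).

[LL] T. Laux, J. Lelmi. Large data limit of the MBO scheme for data clustering: convergence of the dynamics. *J. Mach. Learn. Res.* 24 (2023).

[Ma] R. S. Maier. On crossing event formulas in critical two-dimensional percolation. *J. Stat. Phys.* 111 (2003).

[MBO] B. Merriman, J. K. Bence, S. J. Osher. Motion of multiple junctions: a level set approach. *J. Comput. Phys.* 112 (1994).

[MS] L. Mugnai, C. Seis. On the coarsening rates for attachment-limited kinetics. *SIAM J. Math. Anal.* 45 (2013).

[Mu] W. W. Mullins. The statistical self-similarity hypothesis in grain growth and particle coarsening. *J. Appl. Phys.* 59 (1986).

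[Pe] G. Perelman. Finite extinction time for the solutions to the Ricci flow on certain three-manifolds. arXiv:math/0307245.

[Sm] S. Smirnov. Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits. *C. R. Acad. Sci. Paris* 333 (2001).

[SSW] O. Schramm, S. Sheffield, D. B. Wilson. Conformal radii for conformal loop ensembles. *Comm. Math. Phys.* 288 (2009).

[SW] S. Smirnov, W. Werner. Critical exponents for two-dimensional percolation. *Math. Res. Lett.* 8 (2001).

[Yo] L. C. Young. An inequality of the Hölder type, connected with Stieltjes integration. *Acta Math.* 67 (1936).
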